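# Rationality of Secondary Classes in Families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bloch's conjecture $c_i(E)\in\mathcal F^iCH^i(X)_{\mathbb Q}$, in all degrees, for every complex flat bundle $E$ on a smooth projective variety $X$ defined over $\overline{\mathbb Q}$. Here $\mathcal F$ is the Hodge-theoretic candidate for the Bloch–Beilinson filtration. For an arbitrary smooth complex projective $X$ we prove the same statement for the filtration taken relative to a field of definition of $X$. Reznikov's theorem, that $c_i(E)$ is torsion in Deligne cohomology for $i\ge2$, corresponds to the step $\mathcal F^2$.

## 1. THE THEOREM

**1.1.** Let $E$ be a flat bundle, that is, an algebraic vector bundle with an integrable connection, on a smooth connected complex projective variety $X$. Reznikov proved that $c_i(E)\in H^{2i}_{\mathcal D}(X,\mathbb Z(i))$ is torsion for $i\ge 2$, first for monodromy in $SL_2(\mathbb C)$ [23] and then in general [24]. Iyer and Simpson [18] have carried this over to canonical extensions across a normal crossings divisor.

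These theorems concern the first Abel–Jacobi invariant. The conjecture of Bloch [5], as formulated in [21, Conjecture 1.1], goes further: $c_i(E)$ should lie in the last step $\mathcal F^i$ of the Bloch–Beilinson filtration of $CH^i(X)_{\mathbb Q}$. Since $\mathcal F^2$ is expected to be the kernel of the class map to Deligne cohomology, Reznikov's theorem accounts for $i\le2$. For $i\geq3$ the closest work we know is that of Langer [21]. He proves that certain characteristic classes are torsion in the Chow group under non-rigidity and monodromy hypotheses, and he proves analogues in positive characteristic.

**1.2.** Unless indicated otherwise, Chow groups and (co)homology have rational coefficients. Let $k\subset\mathbb C$ be an algebraically closed field, and from now on let $X$ be defined over $k$. For a smooth $k$-variety $S$, consider the absolute Hodge cohomology [4]
$$H^{2i}_{\mathcal H}(S\times X)=\operatorname{Hom}_{D^b(\mathrm{MHS})}\bigl(\mathbb Q,\ R\Gamma(S_{\mathbb C})\otimes R\Gamma(X_{\mathbb C})(i)[2i]\bigr).$$
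For projective $S$ this is rational Deligne cohomology.

The truncations $\tau_{\le 2i-j}R\Gamma(X_{\mathbb C})$ define the Leray filtration $L^j$. It is multiplicative, and it is preserved by pull-backs and finite étale push-forwards in $S$. Its graded pieces fit into exact sequences
$$0\to \operatorname{Ext}^1_{\mathrm{MHS}}\bigl(\mathbb Q,H^{j-1}(S)\otimes H^{2i-j}(X)(i)\bigr)\to \mathrm{Gr}^j_L\to \operatorname{Hom}_{\mathrm{MHS}}\bigl(\mathbb Q,H^{j}(S)\otimes H^{2i-j}(X)(i)\bigr)\to0. \tag{1}$$
The terms on the left carry the higher Abel–Jacobi invariants.

A class belongs to $\mathcal F^j_kCH^i(X_{\mathbb C})$ if it is the value, at a $k$-generic complex point of some $S$, of an element of $CH^i(S\times X)$ whose class lies in $L^j$. For $k=\overline{\mathbb Q}$ this is the Hodge-theoretic candidate for the Bloch–Beilinson filtration; see Lewis [22] and Kerr–Lewis [20].

**Main Theorem A.** *Let $S$ be a smooth irreducible $k$-variety, and let $\mathcal E$ be a vector bundle on $S\times X$ with an integrable connection relative to $S$. There is a dense open $U\subset S$, defined over $k$, such that*
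$$c_i(\mathcal E)\in L^iH^{2i}_{\mathcal H}(U\times X)\qquad\text{for all } i.$$
*Hence $c_i(E)\in\mathcal F^i_kCH^i(X_{\mathbb C})$ for every flat bundle $E$ on $X_{\mathbb C}$. In particular, if $X$ is defined over $\overline{\mathbb Q}$, Bloch's conjecture holds for the Hodge-theoretic filtration and for all complex flat bundles.*

When $k=\mathbb C$ and $S$ is a point we have $L^2=0$, and we recover the theorems of [23] and [24].

The index $i$ cannot be raised. Take $X$ abelian of dimension $i$ and $S=(\operatorname{Pic}^0X)^i$, and let $\mathcal E$ be the sum of the $i$ Poincaré bundles, which has a relative integrable connection over affine open subsets of $S$. Then $c_i(\mathcal E)$ has a nonzero component in $H^{i,0}(S)\otimes H^{0,i}(X)$, and this survives on every $U$. What remains open is stated in 5.4.

**1.3.** The proof of the Main Theorem is finished in section 5. Reznikov's method is to deform the monodromy into a number field, show that the Borel regulators of all its conjugates vanish, and apply Borel's theorem. For a family, one has to evaluate secondary classes on cycles of positive dimension in the character variety $M_B$, and no analogue of Borel's theorem is known for $M_B$. We reduce to number fields in two steps.

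Consider an irreducible component of the moduli space of Higgs bundles which contains a stable point. A *regular Hitchin fibre* is a connected component of a general fibre of the Hitchin map on it. It is an abelian variety (see 2.2). The first step takes place in the Chow ring.

**Theorem B.** *For each $r$ there are finitely many regular Hitchin fibres $A_j$, defined over $k$ and parametrizing stable Higgs bundles $E_y$ of rank at most $r$, with the following property. If $\Omega\supset k$ is algebraically closed and $E$ is a flat bundle of rank $r$ on $X_\Omega$, then $ch(E)\in CH^*(X_\Omega)$ is a sum of classes $ch(E_y)$ with $y\in\coprod_j A_j(\Omega)$.*

Let $V$ be a connected component of the smooth locus of the variety of irreducible characters. Let $\bar V$ be a smooth projective compactification of $V$ with simple normal crossings boundary. A *punctured polydisc* is the intersection of $V$ with a coordinate polydisc of $\bar V$ in which the boundary is a union of coordinate hyperplanes. Nonabelian Hodge theory maps a regular Hitchin fibre $A$ to $M_B$ by a family of maps $\iota_\lambda$, $\lambda\in\mathbb C^*$.

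**Theorem C.** *For small $\lambda\ne0$ the map $\iota_\lambda$ sends $A$ into one component $V$. For any choice of $\bar V$, it is homotopic in $V$ to a map into a punctured polydisc.*

On a punctured polydisc the secondary classes are computed by iterated residues. These lie in the $K$-theory of a number field, where Reznikov's argument applies.

Theorem C is related to the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson [19]. For curves, the recent proofs of that conjecture [17], [29] compare Hitchin fibres with boundary tori, using the growth of regular functions on $M_B$. We need a weaker conclusion, but in every dimension, and we obtain it by a rescaling argument in the manner of Brody and Zalcman.

## 2. REDUCTION TO ABELIAN VARIETIES

**2.1.** Fix $x\in X(k)$ and a rank $r$, and put $\Gamma=\pi_1(X(\mathbb C),x)$. Let $R_{Hod}$ be the scheme of semistable bundles with vanishing rational Chern classes, equipped with an integrable $\lambda$-connection and a frame at $x$. Put
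$$M_{Hod}=R_{Hod}/\!/GL_r,\qquad M_B=\operatorname{Hom}(\Gamma,GL_r)/\!/GL_r .$$
The first is defined over $k$. The second is affine and defined over $\mathbb Q$. The fibre of $\lambda:M_{Hod}\to\mathbb A^1$ over $0$ is the moduli space $M_{Dol}$ of Higgs bundles. All moduli spaces are given their reduced structure, and a superscript $s$ denotes the stable (irreducible) locus. We use the following results [10], [25], [26], [27].

**Theorem** (Corlette, Simpson).

(a) *$M_{Hod}$ is a quasi-projective good quotient, whose geometric points are Jordan–Hölder classes. Over $M^s_{Hod}$ and $M_B^s$ the quotient maps are principal $PGL_r$-bundles. The associated analytic spaces have the corresponding universal properties for analytic families.*

(b) *The Hitchin map $h:M_{Dol}\to\bigoplus_{j=1}^r H^0(X,S^j\Omega^1_X)$ is proper. For the scaling action of $\mathbb G_m$ on $M_{Hod}$, the limit $\lim_{t\to0}ty$ exists for every $y$.*

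(c) *For $\lambda\neq0$, dividing by $\lambda$ and taking monodromy gives a holomorphic map $\mu$ to $M_B$. It is biholomorphic on each fibre of $\lambda$.*

(d) *Stable Higgs bundles and irreducible flat bundles carry harmonic metrics, unique up to a scalar. Let $\theta$ be the Higgs field and $\nabla=\partial+\bar\partial$ the unitary connection. The operators $(\bar\partial+\lambda\theta^*,\lambda\partial+\theta)$ define a point $\sigma_\lambda(y)\in M_{Hod}$, continuous in $(y,\lambda)\in M_{Dol}\times\mathbb C$. For $\lambda\ne0$, the point $\iota_\lambda(y)=\mu\sigma_\lambda(y)$ is the monodromy of the flat connection*
$$D^\lambda=\nabla+\lambda^{-1}\theta+\lambda\theta^*. \tag{2}$$
*The map $\iota_1:M_{Dol}\to M_B$ is a homeomorphism.*

(e) *Étale locally, $M_{Hod}$ is the product of a fibre of $\lambda$ with $\mathbb A^1$.*

In a smooth family of stable or irreducible objects, the normalized harmonic metric depends smoothly on the parameter. This is the usual application of the implicit function theorem: the linearized equation is elliptic and self-adjoint, and its kernel consists of the scalars.

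There need not be a universal bundle on the stable loci. However, scalars act trivially on
$$W=E^{\otimes r}\otimes(\det E_x)^{-1}.$$
So $W$ descends to a family of Higgs bundles over $M^s_{Dol}$, and to a family of local systems over $M^s_B$ defined over $\mathbb Q$. The induced harmonic metric on $W$ needs no normalization.

**2.2.** The next statement is essentially due to Arapura [1]. We prove it in the form we need.

**Proposition.** *Let $M$ be an irreducible component of $M_{Dol}$ containing a stable point. Put $B=h(M)$ and $g=\dim B$. Then $\dim M=2g$, and all fibres of $h|_M$ have dimension at most $g$. Over a smooth dense Zariski open set $B^0\subset B_{\mathbb C}$, the map $h|_M$ is smooth and its fibres are disjoint unions of abelian varieties. These fibres consist of stable points at which $M_{Dol}$ is smooth.*

*Proof.* *Step 1.* Put $d=\dim M$. A homeomorphism of complex varieties respects irreducible components and their dimensions. So $M$ is homeomorphic to an affine variety of dimension $d$, and $H_j(M)=0$ for $j>d$. A complete subvariety of the quasi-projective variety $M$ has a nonzero homology class. Hence all fibres of $h|_M$ have dimension at most $d/2$, and $g\ge d/2$.

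*Step 2.* For $b\in B$ let $Y_b\subset T^*X$ be the spectral variety, that is, the set of joint eigenvalues of the Higgs field. These form a family $\mathcal Y$, finite over $B\times X$. Let $\tilde{\mathcal Y}$ be a projective resolution of $\mathcal Y$. Choose a smooth dense open $B^0$ such that:

- $\tilde{\mathcal Y}$ is smooth over $B^0$;
- the images $I_b$ of $H^1(Y_b,\mathbb C)\to H^1(\tilde Y_b,\mathbb C)$ form a local system;
- for each $b\in B^0$, over a neighbourhood of some point of $\{b\}\times X$, the space $\tilde{\mathcal Y}=\mathcal Y$ is a disjoint union of graphs of holomorphic families of $1$-forms $\omega_j(b)$.

We claim that $H^1(Y_b,\mathbb C)\to H^1(\tilde Y_b,\mathcal O)$ has rank at least $g$ for $b\in B^0$.

Let $\tau$ be the tautological $1$-form of $T^*X$. Its pull-back to a smooth projective variety is closed. It therefore defines a de Rham cocycle on a smooth projective simplicial resolution of $Y_b$, and $[\tau]\in I_b$ by cohomological descent [11].

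Let $v\in T_bB$. By Cartan's formula, the Gauss–Manin derivative of $[\tau]$ along $v$ is represented by the restriction to $\tilde Y_b$ of the contraction of $d\tau$ with a lift of $v$. This form is independent of the lift, because $d\tau$ vanishes on $\tilde Y_b$. Using local holomorphic lifts, we see that it is holomorphic. On the graphs above it equals $\partial_v\omega_j$. If it is zero, the derivative of the characteristic polynomial along $v$ vanishes on an open subset of $X$, so $v=0$.

Thus $\dim(I_b\cap H^{1,0})\ge g$. Since $I_b$ is stable under complex conjugation, the claim follows.

*Step 3.* Fix $b\in B^0$, and choose a neighbourhood $\mathcal N$ of $Y_b$ in $T^*X$ which deformation retracts onto $Y_b$. Put $G=H^1(\mathcal N,\mathbb C)$. For $\gamma\in G$ let $\mathcal L_\gamma$ be the flat line bundle on $\mathcal N$ with monodromy $\exp\gamma$.

The Higgs bundles with spectral variety in $\mathcal N$ form an open subset of $M_{Dol}$. Such a bundle is the direct image of a coherent sheaf $\mathcal S$ on $\mathcal N$, and we may replace $\mathcal S$ by $\mathcal S\otimes\mathcal L_\gamma$. Locally on $X$ this does not change the Higgs bundle. Since $G$ is connected, it changes neither the Chern classes nor the Hilbert polynomials of subsheaves. So it preserves semistability, stability and polystability. The operation applies to analytic families. By 2.1(a) it defines a holomorphic action of $G$ on this open set, which preserves $h$.

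The action preserves $M$, as $G$ is connected. It also preserves the closed subset $M'\subsetneq M$ of points which are not stable or are singular on $M_{Dol}$.

Let $\Phi=M\cap h^{-1}(b)$, with its reduced structure. Suppose $\gamma$ fixes a point of $\Phi$, represented by a polystable $\mathcal S$. Pull back the isomorphism $\mathcal S\otimes\mathcal L_\gamma\simeq\mathcal S$ to $\tilde Y_b$ and take determinants. On each component the pull-back of $\mathcal S$ has positive rank, so $\mathcal L_\gamma$ becomes torsion in $\operatorname{Pic}^0(\tilde Y_b)$. The identity component of the stabilizer therefore maps to zero in $H^1(\tilde Y_b,\mathcal O)$. By Step 2, every orbit in $\Phi$ has dimension at least $g$.

Comparing with Step 1 gives $d=2g$. The singular locus of $\Phi$ is invariant and has dimension less than $g$, so it is empty. The orbits are open in $\Phi$, hence are its connected components. They are projective quotients of $G$, that is, abelian varieties.

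Finally, if $M'$ meets such a fibre $\Phi$, it meets it in dimension $g$. As $\dim M'<2g$, the set $h(M')$ is not dense in $B$. Remove it from $B^0$ and apply generic smoothness. $\square$

The regular Hitchin fibres are, by definition, the connected components of the fibres over $B^0$.

**2.3. Proof of Theorem B.** For $y\in M_{Hod}(\Omega)$, let $ch(y)\in CH^*(X_\Omega)$ be the Chern character of a representative. It depends only on the Jordan–Hölder class.

Let $O$ be the ring of Puiseux power series over $\Omega$, and let $\Omega'$ be its fraction field. A good quotient is universally submersive, so every $y\in M_{Hod}(O)$ lifts to $R_{Hod}(O)$. Hence the specialization map on Chow groups [14, §20.3] sends $ch(y_{\Omega'})$ to $ch(y_\Omega)$. Scaling does not change the underlying bundle, so we obtain:

$(*)$ *If the generic points of $y,y'\in M_{Hod}(O)$ lie in one $\mathbb G_m(\Omega')$-orbit, then $ch(y_\Omega)=ch(y'_\Omega)$.*

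In particular $ch(y)=ch(\lim_{t\to0}ty)$. Thus $ch(E)$ is a sum of Chern characters of stable Higgs bundles with vanishing Chern classes. Each of them lies on a component $M$ as in 2.2, of rank at most $r$, and there are finitely many such components.

It remains to find, for each $M$, finitely many regular fibres which realize all the classes $ch(y)$, $y\in M(\Omega)$. If $g=0$, then $M$ is a point. Suppose $g>0$.

Graded Noether normalization gives a finite $k$-morphism $\nu:B\to\mathbb A^g$, homogeneous of some degree $e>0$. Put $h'=\nu h$. Choose $b'\in k^g$, nonzero and outside $\nu(B\setminus B^0)$. Then $h'^{-1}(b')$ is a finite union of regular fibres defined over $k$.

Let $y\in M(\Omega)$, and put $y_0=\lim_{t\to0}ty\in h'^{-1}(0)$. The preimage under $h'$ of the line spanned by $b'$ is cut out by $g-1$ equations. All its components have dimension at least $g+1$, so none lies in $h'^{-1}(0)$. Hence there is $y'\in M(O)$ with special point $y_0$ and with $h'(y')=sb'$, $s\ne0$.

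The $\Omega'$-point $s^{-1/e}y'$ lies on the proper variety $h'^{-1}(b')$, so it extends to an $O$-point $y''$ of that variety. By $(*)$ we get $ch(y)=ch(y_0)=ch(y''_\Omega)$. $\square$

## 3. REGULATORS OF FAMILIES

**3.1.** Let $T$ be a smooth manifold, and let $W$ be a smooth complex vector bundle on $T\times X$ with a flat connection along $X$. Extend this to a connection $D$.

We divide out the factors $(2\pi\sqrt{-1})^i$, so that the Chern form $ch_i(D)$ has rational periods. The Cheeger–Simons character $\widehat{ch}_i(D)$ [9] is a homomorphism from $(2i-1)$-cycles to $\mathbb C/\mathbb Q$. Its value on the boundary of a chain is the integral of $ch_i(D)$ over that chain.

Every term of the curvature contains a differential from $T$. As in Bott's vanishing theorem, $ch_i(D)$ therefore has degree at least $i$ along $T$. Let
$$0\le a\le i-2,\qquad q=2i-1-a .$$
For an $a$-cycle $\alpha$ in $T$ and a $q$-cycle $\beta$ in $X$, put
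$$\xi(\alpha,\beta)=\widehat{ch}_i(D)(\alpha\times\beta)\in\mathbb C/\mathbb Q .$$
Since $a+1<i$, this depends only on the homology classes of $\alpha$ and $\beta$. The same remark on $T\times\mathbb R$ shows that it does not depend on the extension $D$. It is natural in $T$.

**3.2.** The first lemma extends Reznikov's vanishing of the volume classes to families.

**Lemma.** *If the family is the pull-back of the family $W$ of 2.1 by a morphism from a smooth complex variety $T$ to $M_B^s$, then $\xi(\alpha,\beta)\in\mathbb R/\mathbb Q$.*

*Proof.* The connections (2) form a smooth family of flat connections over $T\times\mathbb C^*$. So $\xi$ takes the same value for $\lambda=1$ and for $\lambda=-1$. The metric identifies the family at $\lambda=-1$ with the conjugate dual of the family at $\lambda=1$. Passing to the conjugate dual conjugates $\widehat{ch}_i$. Hence $\xi=\bar\xi$. $\square$

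**3.3.** Let $Z=\operatorname{Spec}R$ be a smooth complex affine variety of dimension $a$. A representation $\rho:\Gamma\to GL_N(R)$ gives a family over $Z$. Let $z(\beta)$ be the image of $\beta$ under
$$H_q(X)\to H_q(GL(R))\to K_q(R)_{\mathbb Q},$$
where the last map is the quotient by decomposable elements. Since $\dim Z<i$, Beilinson's regulator [3] takes the form
$$ch_i:K_q(R)_{\mathbb Q}\to H^{a+1}_{\mathcal D}(Z,\mathbb Q(i))=H^a(Z,\mathbb C/\mathbb Q).$$

**Lemma.** *We have $\langle ch_i(z(\beta)),\alpha\rangle=\pm\,\xi(\alpha,\beta)$.*

When $Z$ is a point, this is the comparison problem discussed in [13], taken modulo torsion. We pass through analytic Deligne cohomology, so that no logarithmic connection is needed.

*Proof.* The regulator is obtained by pulling back the universal class $ch_i\in H^{2i}_{\mathcal D}(B_\bullet GL_N,\mathbb Q(i))$ to $Z\times B_\bullet GL_N(R)$ and taking slant products. By additivity of $ch_i$, the slant product kills decomposables. So $ch_i(z(\beta))$ is the slant product of $\beta$ with the pull-back of the universal class to $Z\times B_\bullet\Gamma$.

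The universal simplicial bundle carries Dupont's connection $\sum t_j\,g_j^{-1}dg_j$ [12]. Each term of its curvature contains a holomorphic differential in the group variables, so its $i$-th Chern character form contains at least $i$ of them. Its Cheeger–Simons character therefore defines a class $u$ in the analytic Deligne cohomology of $B_\bullet GL_N$.

Since $H^{2i-1}(BGL_N,\mathbb C)=0$, such a class is determined by its images in $H^{2i}(BGL_N,\mathbb Q)$ and in $\mathbb H^{2i}(B_\bullet GL_N,\Omega^{\ge i}_{an})$. For Beilinson's class, the second image comes from $\mathbb H^{2i}(B_\bullet GL_N,\Omega^{\ge i}_{alg})$. The same is true for $u$, because integrating Dupont's form over the simplices gives algebraic forms.

This algebraic group injects into $H^{2i}(BGL_N,\mathbb C)$, because $H^l(B_\bullet GL_N,\Omega^p_{alg})=0$ for $l\ne p$ ([7], [28]). Both classes lift the topological Chern character. So $u$ is the image of Beilinson's class.

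On $Z\times B_\bullet\Gamma$ there are no holomorphic $i$-forms. Both Deligne cohomology groups reduce there to $H^{2i-1}(\,\cdot\,,\mathbb C/\mathbb Q)$, and $u$ becomes the character of the induced connection. Pulled back to $Z\times X$ by means of a partition of unity, that connection extends the flat connection along $X$. The lemma follows. $\square$

**3.4.** We use Borel's theorem [6], combined with the comparison of the Borel and Beilinson regulators [3], [8].

**Theorem** (Borel, Beilinson). *Let $k_0$ be a number field, $m\ge2$ and $\kappa\in K_{2m-1}(k_0)_{\mathbb Q}$. If $ch_m(\sigma\kappa)\in\mathbb C/\mathbb Q$ lies in $\mathbb R/\mathbb Q$ for every embedding $\sigma:k_0\to\mathbb C$, then $\kappa=0$.*

Let $V$ be a component of the smooth locus of $M_B^s$, with its family $W$. It is defined over $\overline{\mathbb Q}$. Choose $\bar V$ over $\overline{\mathbb Q}$ as well.

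**Proposition.** *If $\alpha\in H_a(V)$ is supported in a punctured polydisc, then $\xi(\alpha,\beta)=0$.*

*Proof.* We may assume that $\alpha$ is a small torus linking $a$ boundary components, or a point if $a=0$. Up to sign, its class in $V$ depends only on a connected component of the corresponding open stratum. So we may centre it at a $\overline{\mathbb Q}$-point $p$ of that stratum.

Over a suitable number field $k_0\subset\mathbb C$, choose a smooth $a$-dimensional slice through $p$, transversal to the stratum. Let $t_1,\dots,t_a$ be local equations of the boundary on it. Let $Z=\operatorname{Spec}R\subset V$ be a dense affine open subset of the slice on which $W_x$ is free. As in 3.3 we obtain $z(\beta)\in K_q(R)_{\mathbb Q}$, now over $k_0$.

Put $m=i-a\ge2$. The flag $\{t_1=0\}\supset\{t_1=t_2=0\}\supset\dots\supset\{p\}$ defines an iterated boundary map
$$\partial:K_q(R)\to K_{q-a}(k_0)=K_{2m-1}(k_0).$$
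For every embedding $\sigma$, the flag also defines an iterated tube $\alpha_\sigma\in H_a(Z_\sigma(\mathbb C))$. This is the torus $|t_j|=\epsilon_j$, with $\epsilon_1\ll\dots\ll\epsilon_a\ll1$. For the given embedding its image in $V$ is $\pm\alpha$.

By Riemann–Roch for higher $K$-theory [15], the regulator takes the boundary map along a smooth principal divisor to the residue. The residue is dual to the tube map. Applying this $a$ times, and then 3.3, gives
$$ch_m(\sigma\,\partial z(\beta))=\pm\,\xi(\alpha_\sigma,\beta).$$
The family $W$ over $M^s_B$ is defined over $\mathbb Q$, so 3.2 applies to every $Z_\sigma$. Thus all the right-hand sides are real. By Borel's theorem $\partial z(\beta)=0$, and the same formula gives $\xi(\alpha,\beta)=0$. $\square$

## 4. HITCHIN FIBRES IN THE CHARACTER VARIETY

**4.1.** We now prove Theorem C. Let $A$ be a regular Hitchin fibre of dimension $g$. We may assume $g>0$.

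By 2.2 and 2.1(e), $M_{Hod}$ is smooth over $\mathbb A^1$ near $A$. So $A$ has a neighbourhood $\mathcal U\subset M^s_{Hod}$ with a $C^\infty$ product structure
$$\mathcal U\simeq A\times\{w\in\mathbb C^g:|w|<2\}\times\{|\lambda|<2\epsilon\}.$$
We arrange that on the fibre $\mathcal U_0$ the function $w$ is the Hitchin map, written in holomorphic coordinates of $B^0$.

By 2.1(c), $\mu$ is an open map from the connected set $\mathcal U\setminus\mathcal U_0$ into one component $V$. For small $\lambda\neq0$ we have $\sigma_\lambda(A)\subset\mathcal U_\lambda$, so $\iota_\lambda(A)\subset V$. By continuity at $\lambda=0$, the map $\sigma_\lambda|_A$ is homotopic in $\mathcal U_\lambda$ to each slice $y\mapsto(y,w,\lambda)$. It is therefore enough to find one slice, with $\lambda\ne0$, which $\mu$ sends into a punctured polydisc.

For every $f\in\mathcal O(M_B)$ there is a constant $C>0$ with
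$$|\lambda|\log|f\circ\mu|\le C\qquad(|w|\le1,\ 0<|\lambda|\le\epsilon). \tag{3}$$
Indeed, $f$ is a polynomial in traces of monodromies. Locally on $\mathcal U$ there is a holomorphic family of $\lambda$-connections. Along a fixed loop, the associated flat connections have matrices of size $O(1/|\lambda|)$. Gronwall's inequality and compactness give (3).

**4.2.** Let $\lambda_n\to0$ be nonzero numbers such that $\lambda_n/|\lambda_n|$ converges, and let $w_n\to w_\infty$ with $|w_\infty|<1$. Put $P=A\times\mathbb C^g$ and
$$j_n(y,u)=(y,\ w_n+|\lambda_n|u,\ \lambda_n)\in\mathcal U_{\lambda_n}.$$
On any compact subset of $P$ this is defined for large $n$.

**Lemma.** *There is a complex structure on $P$ with the following properties.*

(i) *Near each point, $P$ has holomorphic coordinates which are $C^\infty$ limits of pull-backs by $j_n$ of holomorphic coordinates on $\mathcal U_{\lambda_n}$.*

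(ii) *The universal cover of $P$ is $\mathbb C^{2g}$. On it, $u$ differs from a real-linear map by a bounded function.*

*Proof.* Let $A_\infty\subset\mathcal U_0$ be the abelian variety $w=w_\infty$. Cover it by holomorphic charts $(z,w',\lambda)$ of $\mathcal U$ in which $w'=w$ on $\mathcal U_0$. Then $w'-w=\lambda\phi+\bar\lambda\psi$ with $\phi,\psi$ smooth.

The functions $z$ and $(w'-w_n)/|\lambda_n|$ are holomorphic coordinates on $\mathcal U_{\lambda_n}$. Their pull-backs converge to $z|_{A_\infty}$ and to $u+\phi_\infty(y)$, where $\phi_\infty$ is smooth.

For a second chart, $(w''-w')/\lambda$ is holomorphic. So the two limits of the second coordinate differ by a holomorphic function on an open subset of $A_\infty$. The limit coordinates thus make $P$ a holomorphic principal $\mathbb C^g$-bundle over $A_\infty$. This proves (i).

Write $A_\infty=\mathbb C^g/\Lambda$. The map $H^1(A_\infty,\mathbb C)\to H^1(A_\infty,\mathcal O)$ is onto, so the bundle comes from a homomorphism $\chi:\Lambda\to\mathbb C^g$. That is,
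$$P=(\mathbb C^g\times\mathbb C^g)/\{(l,\chi(l)):l\in\Lambda\}.$$
Extend $\chi$ real-linearly. The function $(z,v)\mapsto v-\chi(z)$ descends to $P$. Like $u$, it is equivariant under fibre translations. The difference of the two is a continuous function on the compact space $A_\infty$, which proves (ii). $\square$

By (i), Montel's theorems apply, chart by chart, to pull-backs by $j_n$ of holomorphic functions on $\mathcal U_{\lambda_n}$. The limits are holomorphic on $P$.

**4.3. Lemma.** *Let $f\in\mathcal O(M_B)$ be not identically zero on $V$. The sequences $\lambda_n,w_n$ can be chosen so that, on each compact subset of $P$, the function $f\mu j_n$ has no zeros for large $n$.*

*Proof.* Since $\mu$ is open, $f\mu$ does not vanish on any nonempty open set. So there is a holomorphic section $c$ of $\lambda$ over a small disc about $0$, lying in $|w|\le1/2$, with $f\mu c\not\equiv0$ on the punctured disc. Apply Cauchy's inequality to a nonzero Laurent coefficient of $f\mu c$. This gives a sequence $\lambda_n\to0$ with
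$$|\lambda_n|\log|f\mu c(\lambda_n)|\ge-1 .$$

Put $Q=4(C+1)$, with $C$ as in (3). On the part of $\mathcal U_{\lambda_n}$ where $|w|\le1$, let $(y_n,w_n)$ be a maximum point of
$$|\lambda_n|\log|f\mu|-Q|w|^2 .$$
The maximum is at least $-1-Q/4$. For $|w|\ge3/4$ the function is at most $C-9Q/16$, which is smaller. Hence $|w_n|\le3/4$. Pass to a subsequence along which $y_n$, $w_n$ and $\lambda_n/|\lambda_n|$ converge.

Let $f_n=f\mu j_n/f\mu j_n(y_n,0)$. On any compact set and for large $n$, maximality gives
$$\log|f_n(y,u)|\le 2Q\operatorname{Re}\langle u,w_n\rangle+Q|\lambda_n||u|^2 .$$
A subsequence therefore converges locally uniformly to a holomorphic function $f_\infty$ on $P$. It satisfies $f_\infty(y_\infty,0)=1$ and $\log|f_\infty|\le2Q\operatorname{Re}\langle u,w_\infty\rangle$.

By 4.2(ii), there is a complex-linear form $\ell$ on $\mathbb C^{2g}$ such that $e^{-\ell}f_\infty$ is bounded. By Liouville's theorem it is a nonzero constant. So $f_\infty$ has no zeros, and the lemma follows from the locally uniform convergence. $\square$

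**4.4. End of the proof of Theorem C.** Embed $\bar V$ in a projective space, with homogeneous coordinates $s_0,\dots,s_m$ that are linearly independent on $\bar V$. Choose $f\in\mathcal O(M_B)$, not identically zero on $V$, which vanishes at every point of $V$ where some $s_p$ or some $s_p-s_{p'}$ ($p\ne p'$) vanishes. Take the sequences given by 4.3.

Fix a point of $P$. After passing to a subsequence and renumbering, $|s_0|$ is the largest coordinate at the image of this point under every $\mu j_n$.

On each compact set, the functions $(s_p/s_0)\circ\mu j_n$, $p\neq0$, omit the values $0,1,\infty$ for large $n$. They are bounded at the fixed point. By Montel's theorem on omitted values, a subsequence converges locally uniformly to holomorphic functions on $P$. By Hurwitz's theorem, each limit is constant or omits $0$ and $1$. Since $P$ is covered by $\mathbb C^{2g}$, Picard's theorem shows that it is constant in either case.

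Thus the maps $\mu j_n(\,\cdot\,,0):A\to V$ converge uniformly to a point of $\bar V$. For large $n$ the image lies in a punctured polydisc around that point. By 4.1 this proves Theorem C. $\square$

## 5. PROOF OF THE MAIN THEOREM

**5.1.** Let $A$ be a regular Hitchin fibre, and consider the holomorphic bundle $W$ on $A\times X$. Its Higgs field $\theta$ is a holomorphic $\operatorname{End}W$-valued $1$-form with $\theta\wedge\theta=0$. Let $\nabla$ be the Chern connection on $A\times X$ of the fibrewise harmonic metric. Formula (2) now defines connections $D^\lambda$ on $A\times X$ which are flat along $X$.

By Theorem C and 3.4, the invariants $\xi$ of this family vanish for small $\lambda$. By 3.1 they do not depend on $\lambda$. So for all $\lambda\in\mathbb C^*$ and $a\le i-2$,
$$\widehat{ch}_i(D^\lambda)(\alpha\times\beta)=0\ \text{ in }\mathbb C/\mathbb Q,\qquad\alpha\in H_a(A),\ \beta\in H_{2i-1-a}(X). \tag{4}$$

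The connections $D^\lambda$ need not be compatible with the holomorphic structure of $W$. The next lemma deals with this. Here $F^i$ denotes the Hodge filtration.

**Lemma.** *The character $\widehat{ch}_i(D^\lambda)-\widehat{ch}_i(\nabla)$ is given by a form $CS_\lambda$ which is a Laurent polynomial in $\lambda$ with constant term in $F^i$.*

*Proof.* The curvature of $\nabla+u\theta+v\theta^*$ is
$$R_{u,v}=\bigl(R_\nabla+uv[\theta,\theta^*]\bigr)+u\nabla\theta+v\nabla\theta^* ,$$
and the three terms have types $(1,1)$, $(2,0)$ and $(0,2)$. Transgress along the segments from $(u,v)=(0,0)$ to $(\lambda^{-1},0)$, and then to $(\lambda^{-1},\lambda)$.

The first segment contributes only negative powers of $\lambda$. The second contributes a constant multiple of
$$\int_0^1\operatorname{tr}\bigl(\lambda\theta^*\wedge R_{\lambda^{-1},\,s\lambda}^{\,i-1}\bigr)\,ds .$$
A monomial with $p$ factors $\nabla\theta$ and $p'$ factors $\nabla\theta^*$ has degree $1-p+p'$ in $\lambda$. Its holomorphic degree is $i-1+p-p'$. If the first number is zero, the second equals $i$. $\square$

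**5.2. Proposition.** *For every $i$ we have $ch_i(W)\in L^iH^{2i}_{\mathcal H}(A\times X)$.*

*Proof.* The group $H^{2i}_{\mathcal H}(A\times X)$ is an extension of the group of Hodge classes by $\bigoplus_aJ_a$, where
$$J_a=H^{(a)}_{\mathbb C}\big/\bigl(F^i+H^{(a)}\bigr),\qquad H^{(a)}=H^a(A)\otimes H^{2i-1-a}(X).$$
We have $J_a\subset L^{a+1}$.

Following Beauville [2], we decompose under the operator $\varphi=([2]\times\mathrm{id})^*$, which acts on $H^a(A)$ by $2^a$. Let $\pi_a$ be a polynomial in $\varphi$ with rational coefficients, congruent to $\delta_{aj}$ modulo $(\varphi-2^j)^2$ for $0\le j\le 2g$. The $\pi_a$ act as the projectors onto the generalized eigenspaces.

By (1), the eigenvalues of $\varphi$ on the quotient by $L^i$ are among the $2^j$ with $j<i$. So $\pi_ach_i(W)\in L^i$ for $a\ge i$.

For $a<i$, the topological class of $\pi_ach_i(W)$ is zero, because $ch_i(D^\lambda)$ has degree at least $i$ along $A$. So $\pi_ach_i(W)\in J_a$, which settles $a=i-1$. We show that this element vanishes when $a\le i-2$.

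The character $\pi_a\widehat{ch}_i(\nabla)$ has zero topological class, so it is given by a form $\eta$. Here $d\eta$ has type $(i,i)$. Give $A\times X$ a product Kähler metric, and let $\mathsf H_a$ denote harmonic projection followed by projection onto $H^{(a)}_{\mathbb C}$.

The character of the Chern connection lifts the Deligne class [16]. Choose $\eta'\in F^i$ with $d\eta'=d\eta$. Then $\pi_ach_i(W)$ is represented, up to sign, by the closed form $\eta-\eta'$. Since harmonic projection preserves $F^i$, it is also represented by $\mathsf H_a\eta$.

Put $\eta_\lambda=\eta+\pi_aCS_\lambda$. This form gives the character $\pi_a\widehat{ch}_i(D^\lambda)$. Hence $d\eta_\lambda$ has degree at least $i$ along $A$. By (4), the integrals of $\eta_\lambda$ over the cycles $\alpha\times\beta$ with $\dim\alpha=a$ are rational.

Consider the Hodge decomposition of $\eta_\lambda$. Its coexact part is $d^*G\,d\eta_\lambda$, where $G$ is Green's operator. For a product metric, $G$ preserves the degree along $A$, and $d^*$ lowers it by at most one. So the coexact part has degree at least $i-1>a$ along $A$, and its integral over $\alpha\times\beta$ is zero.

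It follows that $\mathsf H_a\eta_\lambda$ is a rational class for every $\lambda\in\mathbb C^*$. It is a Laurent polynomial in $\lambda$, so it is constant and equal to its constant term. By the lemma of 5.1, that term is congruent to $\mathsf H_a\eta$ modulo $F^i$. Thus $\mathsf H_a\eta\in F^i+H^{(a)}$, as required. $\square$

**5.3. Proof of Main Theorem A.** Let $A_j$ be one of the abelian varieties of Theorem B, and let $r_j$ be the rank of the Higgs bundles it parametrizes. Let $\zeta_j\in CH^*(A_j\times X)$ be the unique $r_j$-th root of $ch(W)$ with constant term $r_j$. It is given by the binomial series.

Since $L$ is multiplicative, $\bigoplus_iL^iH^{2i}_{\mathcal H}(A_j\times X)$ is a ring. By 5.2 it contains the class of $\zeta_j$. At a geometric point $y$ we have $W_y\simeq E_y^{\otimes r_j}$, so $y^*\zeta_j=ch(E_y)$.

Apply Theorem B to the geometric generic fibre of $\mathcal E$, with $\Omega=\overline{k(S)}$. We get an identity
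$$ch(\mathcal E_\Omega)=\sum_l y_l^*\zeta_{j_l}\quad\text{in }CH^*(X_\Omega).$$
There are a dense open $U\subset S$ and a finite étale cover $U'\to U$, both over $k$, such that the $y_l$ extend to morphisms $U'\to A_{j_l}$ and the identity holds in $CH^*(U'\times X)$.

Hence $ch_i(\mathcal E)\in L^iH^{2i}_{\mathcal H}(U'\times X)$ for all $i$. Pushing forward gives the same over $U$. Newton's formulas and multiplicativity then give $c_i(\mathcal E)\in L^i$.

Finally, every flat bundle on $X_{\mathbb C}$ is defined over a finitely generated extension of $k$. It is therefore the fibre of such a family $\mathcal E$ at a $k$-generic point. $\square$

**5.4.** The same proof applies to semistable Higgs bundles with vanishing rational Chern classes, since 2.3 treats every point of $M_{Hod}$.

Two stronger statements are not proved here. The first concerns a variety $X$ with no model over $\overline{\mathbb Q}$. One can then spread out $X$ together with the bundle, and obtain a filtration $\mathcal F_{\overline{\mathbb Q}}$ finer than $\mathcal F_k$. Bloch's conjecture predicts $c_i(E)\in\mathcal F^i_{\overline{\mathbb Q}}$. Theorem B reduces this to the classes $\zeta_j$, but the rest of our argument does not carry over. The monodromy of the spread acts on $M_B$ and need not preserve the punctured polydisc of section 4, and 5.2 uses compactness of the parameter space.

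The second is the expected consequence of Bloch's conjecture that $c_i(E)$ is torsion modulo algebraic equivalence [21]. To deduce it from Theorem A one would need properties of the filtration that are still conjectural.
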